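\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\fcal}{\mathcal{F}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}
\newtheorem{prop}[lem]{{\sc Proposition}}

\title{Almost all eigenvalues of an ellipse are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every ellipse other than a disc, all but
$O(N^{3/4+\epsilon})$ of the first $N$ Dirichlet (or Neumann) eigenvalues
are simple.
\end{abstract}

\maketitle

An eigenvalue of the Laplacian on a bounded plane domain $\Omega$ is called
simple if its eigenspace is one dimensional. We fix the Dirichlet or the
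Neumann boundary condition, list the eigenvalues
$\lambda_1^2\le\lambda_2^2\le\cdots$ with multiplicity, and put
$$N_{\rm mult}(\lambda)=\#\{j:\ \lambda_j\le\lambda,\ \ \lambda_j^2
\text{ is not simple}\}.$$
By Weyl's law the total number of $\lambda_j\le\lambda$ is of order
$\lambda^2$. We therefore say that almost all eigenvalues are simple if
$N_{\rm mult}(\lambda)=o(\lambda^2)$. Our main result is that ellipses have
this property, with a power saving and with no restriction on the
eccentricity.

\begin{maintheo}\label{MAIN}
Let $\Omega$ be an ellipse which is not a disc, with Dirichlet or Neumann
boundary condition. Then for every $\epsilon>0$,
$$N_{\rm mult}(\lambda)=O_{\Omega,\epsilon}\big(\lambda^{3/2+\epsilon}\big).$$
Equivalently, all but $O_{\Omega,\epsilon}(N^{3/4+\epsilon})$ of the first
$N$ eigenvalues are simple.
\end{maintheo}

Thus Hadamard's variational formula applies individually to almost every
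separated eigenfunction. One consequence is that the infinitesimal spectral
rigidity of the ellipse, proved by Hezari and Zelditch \cite{HZ1,HZ2},
survives the loss of any set of eigenvalues of density zero. Let
$\partial\Omega_\mu$ be the image of $\partial\Omega$ under
$x\mapsto x+\rho_\mu(x)\nu_x$, where $\nu$ is the outer normal and
$\rho_\mu$ is a $C^1$ curve in $C^\infty(\partial\Omega)$ with $\rho_0=0$. A
dot denotes the derivative at $\mu=0$.

\begin{maincor}\label{RIGID}
Let $\Omega$ be an ellipse which is not a disc, and let $\rho_\mu$ be
symmetric in both axes. If the Dirichlet eigenvalues satisfy
$\dot\lambda_j=0$ for all $j$ outside a set of density zero, then
$\dot\rho=0$.
\end{maincor}

For rectangles and discs, multiplicities are a matter of number theory. In
particular, Siegel's theorem on the zeros of Bessel functions \cite{Si} shows
that almost all eigenvalues of a disc are exactly double. No such theorem is
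available for Mathieu functions. Hezari and Zelditch pointed out in
\cite{HZ1} that it was not known whether a large part of the spectrum of an
ellipse is simple. In \cite{HZ2} they listed the multiplicities as an open
problem, and conjectured that they are at most two for generic ellipses.

The closest prior result is due to Hillairet and Judge \cite{HJ}, who proved
that the whole spectrum is simple outside a countable set of eccentricities.
Their proof uses analytic perturbation theory in the eccentricity, and it
gives no information about an ellipse chosen in advance. The advance in
Theorem \ref{MAIN} is that it holds for every ellipse. Such a statement must
allow some multiple eigenvalues. For instance, the lowest Dirichlet eigenvalue
that is odd across the major axis has index at most three near the disc and
arbitrarily large index for thin ellipses, so it crosses other eigenvalues as
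the eccentricity varies.

The proof treats an equality between two eigenvalues as an integer point near
a transcendental hypersurface in $\R^4$. We count such points by the
determinant method of Bombieri and Pila \cite{BP}, iterated as in
Pila--Wilkie \cite{PW}. The use of Weierstrass division in the iteration is an
idea of Binyamini and Novikov \cite{BN}, and points near definable sets were
counted by Habegger \cite{Ha}. The main new step is to rule out the affine
planes that survive this count. Each of them would be a hidden symmetry of the
spectrum, like $(k,l)\mapsto(l,k)$ for the square.

\subsection{\label{COIN}Coincidences in the joint spectrum}

We scale $\Omega$ so that its foci are $(\pm1,0)$, and use the coordinates
$(\cosh u\cos v,\,\sinh u\sin v)$ with $0\le u\le u_0$. Put
$A=\cosh^2u_0>1$. Each eigenspace with $\lambda>0$ has a basis of real
separated eigenfunctions $U(u)V(v)$, which we call modes, where
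\begin{equation}\label{SEP}
U''+\lambda^2(\cosh^2u-z)U=0,\qquad V''+\lambda^2(z-\cos^2v)V=0 .
\end{equation}
The separation constant $z\in(0,A)$ specifies a confocal caustic. Its singular
values are $z=1$ (rays through the foci) and $z=A$ (gliding rays). We measure
the distance to them by
$$\delta(z)=\min\big(|z-1|,\,A-z\big),\qquad
\omega(z)=\min\big(|z-1|,\,(A-z)^{3/2}\big).$$
The action curve is $\Gamma=(I,S)$, where
\begin{equation}\label{ACT}
\begin{aligned}
I(z)&=\int_0^{\pi/2}(z-\cos^2v)_+^{1/2}\,dv,\\
S(z)&=\cosh u_0-\int_{u_0}^\infty\Big(\sqrt{\cosh^2u-z}-\sinh u\Big)du .
\end{aligned}
\end{equation}

Fix $0<\eta<\frac1{10}$ and let $T$ be large. All constants may depend on
$\Omega$ and $\eta$. A point $(\lambda,z)\in[T,2T]\times[0,A)$, or a mode with
these parameters, is called regular if $\omega(z)\ge T^{\eta-1}$. We will see
that for a regular mode the vector $\frac4\pi\lambda\Gamma(z)$ is within
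$o(1)$ of a point $n\in\Z^2$, which we call the label of the mode. A
coincidence is a pair $(n,n')\in\Z^4$ formed by the labels of two distinct
regular modes with the same $\lambda$.

\begin{maintheo}\label{COUNT}
\begin{itemize}
\item[(a)] The coincidences lie on $O(T^{4\eta})$ irreducible algebraic
varieties in $\C^4$, of dimension at most two and of bounded degree.
\item[(b)] For each invertible affine map $\alpha$ of $\R^2$, the number of
coincidences with $n'=\alpha(n)$ is $O(T^{1+4\eta})$, uniformly in $\alpha$.
\end{itemize}
\end{maintheo}

Theorem \ref{MAIN} follows by applying Pila's bound \cite{Pi} to those
varieties in (a) that are not planes.

\subsection{Tunneling doublets}

A positive proportion of the modes have $z>1$, and these come in pairs
corresponding to the two directions of travel around an elliptic caustic. The
two eigenvalues in a pair agree to all orders in $\lambda^{-1}$ (see
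\cite{WWD}), so an asymptotic expansion in powers cannot separate them. We
separate them in Lemma \ref{SPLIT} by continuing the modes to the exterior of
the ellipse, where there is no barrier. This is the reason for defining $S$ by
an exterior integral.

\subsection{Difficulties and limits of the method}

The Bohr--Sommerfeld conditions for the ellipse go back to Keller and Rubinow
\cite{KR}. For the general theory near regular tori see \cite{CdV}. To obtain
a power saving we need these conditions to all orders, and uniformly as $z$
approaches $1$ or $A$. We therefore prove them in the required form. A further
difficulty is that near $z=A$ the action curve is to leading order a cuspidal
cubic, so that its transcendence is visible only in higher order terms. This
is dealt with in Lemma \ref{ZERO}.

The exponent $3/2$ comes from quadric surfaces in Theorem \ref{COUNT}(a), and
we do not claim that it is sharp. Nor do we decide whether the multiplicities
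of a given ellipse are bounded.

\section{Bohr--Sommerfeld conditions for the ellipse}

\subsection{Background on Mathieu functions}

We use three classical facts, for which we refer to \cite{MS} and
\cite[Chapter 28]{DLMF}. The Mathieu parameter is $q=\lambda^2/4\ne0$.

\begin{itemize}
\item[(M1)] The modes are the products $Ce_m(u)\,ce_m(v)$ and
$Se_m(u)\,se_m(v)$ which satisfy the boundary condition at $u_0$. The
functions $U$ and $V$ are both even or both odd, and $V$ is even or odd about
$\pi/2$. This gives four symmetry classes.
\item[(M2)] (Ince's theorem, \cite[\S28.5(i)]{DLMF}.) The equation for $V$
never has two independent $2\pi$-periodic solutions. Hence a mode is
determined by $(\lambda,z)$.
\item[(M3)] (\cite[\S\S28.20, 28.22]{DLMF}.) As $u\to+\infty$, both $Ce_m$
and $Se_m$ are constant multiples of
$(\cosh u)^{-1/2}\big(\cos(\lambda\cosh u-\frac{m\pi}2-\frac\pi4)+o(1)\big)$.
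\end{itemize}

The bounds $0<z<A$ follow on multiplying the equations \eqref{SEP} by $U$ and
$V$ and integrating.

\subsection{The action curve}

Let $g(t)=t(t-1)(t-z)$. Substituting $t=\cos^2v$ and $t=\cosh^2u$ in
\eqref{ACT}, and using the equality of the two real periods of $dt/\sqrt g$,
we get
\begin{equation}\label{DER}
I'=\frac14\int_0^{\min(1,z)}\frac{dt}{\sqrt g}
=\frac14\int_{\max(1,z)}^\infty\frac{dt}{\sqrt g},\qquad
S'=\frac14\int_A^\infty\frac{dt}{\sqrt g}.
\end{equation}
Since $\Gamma(1)=(1,\sqrt A)$, it follows that
\begin{equation}\label{INT}
S(z)-I(z)=\int_0^{u_0}(\cosh^2u-z)_+^{1/2}\,du\qquad(0\le z\le A).
\end{equation}
The second formula for $I'$ continues $\Gamma$ analytically to $z\le0$. We
regard $\Gamma$ as a pair of analytic arcs, defined on $(-\infty,1)$ and on
$(1,A)$. The function $S$ is analytic with $S'>0$ on all of $(-\infty,A)$, and
$S\to-\infty$ as $z\to-\infty$.

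By the expansion of the complete elliptic integral
\cite[\S19.12]{DLMF}, on either side of $z=1$ we have
$I=a(z)+b(z)\log|z-1|$, with $a,b$ holomorphic at $1$, $b(1)=0$ and
$b'(1)=-\frac14$. At $z=A$ the function $I$ is holomorphic, and by
\eqref{INT}, $S-I$ is $(A-z)^{3/2}$ times a non-vanishing holomorphic
function. Put
$$J_0=\det(\Gamma,\Gamma'),\qquad K_0=\det(\Gamma',\Gamma'').$$
With $c$ denoting various positive constants, we obtain
\begin{equation}\label{ENDS}
\begin{array}{lll}
|J_0|\sim c\,|\log\delta|,&\quad|K_0|\sim c\,\delta^{-1}&\quad(z\to1),\\[2pt]
|J_0|\sim c\,\delta^{1/2},&\quad|K_0|\sim c\,\delta^{-1/2}&\quad(z\to A).
\end{array}
\end{equation}

\begin{lem}\label{CURVE}
\begin{itemize}
\item[(a)] On $[0,A)\setminus\{1\}$ we have $J_0<0$, and $K_0$ has the sign of
$z-1$.
\item[(b)] No non-zero polynomial vanishes on a subarc of $\Gamma$.
\item[(c)] Suppose that $L\Gamma(z)=\Gamma(\phi(z))$ on an open interval,
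where $L\in GL_2(\R)$ and $\phi$ is an analytic diffeomorphism onto its image.
Then $\phi(z)\equiv z$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $0\le I<S$ and $0<S'<I'$, so $J_0<0$. For $z>1$ we have
$I''<0<S''$, so $K_0>0$. For $z<1$, the numbers $2S''/S'$ and $2I''/I'$ are
the means of the decreasing function $(t-z)^{-1}$ with respect to
$dt/\sqrt g$, over $(A,\infty)$ and $(1,\infty)$ respectively. The first is
smaller, so $K_0<0$.

(b) Otherwise $I$ would be an algebraic function of $S$ along one of the two
arcs. But $dI/dS\sim c\,\big|\log|S-\sqrt A|\big|$ as $z\to1$, which is
incompatible with a Puiseux expansion.

(c) Extend $\phi$ to a maximal interval, within the arc in question, on which
the identity holds. At each end of each arc, either $\Gamma$ is unbounded or,
by \eqref{ENDS}, its curvature is unbounded. Both properties are preserved by
$L$. So at an endpoint of the maximal interval, either $z$ and $\phi(z)$ both
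tend to ends, or neither does. In the second case two analytic arcs through a
point agree on one side of it, hence on both sides, contrary to maximality.
Thus $L$ maps a whole arc onto a whole arc.

At $z=A$, both $\Gamma$ and its limiting tangent are parallel to $(1,1)$. At
$z=1$ we have $\Gamma=(1,\sqrt A)$, and the limiting tangent is parallel to
$(1,0)$. So $z=1$ is the only finite end at which the tangent line misses the
origin. Hence $L$ fixes $(1,\sqrt A)$ and preserves the line spanned by
$(1,0)$. It therefore preserves the second coordinate. This gives
$S\circ\phi=S$, and $S$ is injective.
\end{proof}

\subsection{Counting modes by their zeros}

\begin{lem}\label{NODAL}
A mode is determined by its symmetry class and by the numbers $k$ and $l$ of
zeros of $V$ in $(0,\pi/2)$ and of $U$ in $(0,u_0)$. For $\lambda\ge2$,
\begin{equation}\label{KL}
(k,l)=\frac\lambda\pi\big(I(z),\,S(z)-I(z)\big)+O(\log\lambda),
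\end{equation}
uniformly in $z$. Consequently only $O(T^{1+\eta}\log T)$ modes with
$\lambda\in[T,2T]$ fail to be regular, and $O(\log^2T)$ regular modes can have
the same label.
\end{lem}

\begin{proof}
Suppose that the modes $(\lambda,z)$ and $(\tilde\lambda,\tilde z)$ have the
same class and the same $k,l$. By Sturm's comparison theorem the affine
function $\lambda^2(t-z)-\tilde\lambda^2(t-\tilde z)$ has a zero in $(0,1)$
and a zero in $(1,A)$. So it vanishes, and the modes coincide.

Next let $y$ be a real solution of $y''+\lambda^2Qy=0$ on a bounded interval,
with $Q$ monotone and bounded. The set where $Q\le\lambda^{-2}$ contains
$O(1)$ zeros. On its complement, the angle defined by
$\tan\theta=\lambda Q^{1/2}y/y'$ satisfies
$\theta'=\lambda Q^{1/2}+\frac{Q'}{4Q}\sin2\theta$. Thus $y$ has
$\frac\lambda\pi\int Q_+^{1/2}+O(\log\lambda)$ zeros, which with \eqref{INT}
gives \eqref{KL}.

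If a mode is not regular, then either $l$ or $l-(\sqrt A-1)k$ is
$O(T^\eta\log T)$. If it is regular, its label determines $(k,l)$ up to
$O(\log T)$.
\end{proof}

\subsection{Quantization to all orders}

\begin{prop}\label{BS}
There are real analytic maps $\Gamma_k:[0,A)\setminus\{1\}\to\R^2$, $k\ge1$,
with the following properties.
\begin{itemize}
\item[(i)] For each $z_0$ in their domain, $\Gamma$ and $\Gamma_k$ extend
holomorphically to the disc $|z-z_0|\le\delta(z_0)/10$, and there
$|\Gamma_k|\le C_k\,\omega(z_0)^{-k}$.
\item[(ii)] On each side of $z_*=1$, and to the left of $z_*=A$, the
components of $\Gamma$ and $\Gamma_k$ have the form $a(s)+b(s)\log s$, where
$s=|z-z_*|^{1/2}$ and $a,b$ are meromorphic at $s=0$.
\item[(iii)] Put
$$F_M(\lambda,z)=\frac4\pi\Big(\lambda\Gamma(z)+\sum_{k=1}^M
\lambda^{-k}\Gamma_k(z)\Big).$$
For each large fixed $M$, and large $T$, every regular mode satisfies
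$F_M(\lambda,z)\in\Z^2+O_M(T^{4-\eta M})$.
\end{itemize}
\end{prop}

By (i) the lattice point in (iii) is the one nearest to
$\frac4\pi\lambda\Gamma(z)$. This justifies the definition of the label in
\S\ref{COIN}.

\begin{proof}
We use the complex WKB method along progressive paths (see \cite{Ol}). The
equations \eqref{SEP} are the restrictions to the real axis and to $u=iv$ of
$$y''+\lambda^2Qy=0,\qquad Q=t-z,\qquad t=\cosh^2u .$$
The function $p=y'/y$ solves $p'+p^2+\lambda^2Q=0$. This equation has the
formal solution $\sum_{k\ge-1}(i\lambda)^{-k}p_k$, where
$$p_{-1}=\sqrt Q,\qquad 2\sqrt Q\,p_{k+1}=-p_k'-\sum_{j=0}^kp_jp_{k-j}.$$
Thus $p_0=-Q'/(4Q)$. By induction, $p_k$ is a linear combination of terms
$Q^{-k/2}\prod_i(Q^{(j_i)}/Q)$ with $\sum j_i=k+1$. Since $t'^2=4t(t-1)$ and
$t''=4t-2$, there are real polynomials $R_k(t,z)$ such that
\begin{equation}\label{PK}
p_k=R_k\,Q^{-\frac{3k+2}2}\ \ (k\text{ odd}),\qquad
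p_k=t'R_k\,Q^{-\frac{3k+2}2}\ \ (k\text{ even}).
\end{equation}

The radial path is $[u_0,\infty)$. For $z>1$, the angular path is $u=iv$ with
$0\le v\le\pi/2$. For $z<1$, it follows $u=iv$ from $t=1$ to
$t=t_1:=(1+z)/2$, and then follows the lift of the semicircle
$t=t_1e^{i\theta}$, $0\le\theta\le\pi$. On the angular paths
$|Q|\ge c(|z-1|+|t-1|)$, and we put $\ell=|Q|^{1/2}$. On the radial path
$Q\ge c(A-z+u-u_0)$ and $Q$ grows like $e^{2u}$, and we put
$\ell=\min(1,|Q|)$. In all cases $|Q^{(j)}/Q|\le C_j\ell^{-j}$. Therefore
$|p_k|\le C_k\ell^{-1}(\ell|Q|^{1/2})^{-k}$, and
\begin{equation}\label{EST}
\ell|Q|^{1/2}\ge c\,\omega(z),\qquad
\int|p_k|\,|du|\le C_k\,\omega(z)^{-k}\quad(k\ge1).
\end{equation}
These bounds persist if the path belonging to $z_0$ is kept fixed while $z$
moves in the disc in (i), since then $|t-z|\ge\frac45|t-z_0|$.

Now let $(\lambda,z)$ be regular, and put
$p^M=\sum_{k=-1}^M(i\lambda)^{-k}p_k$. The remainder
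$R=(p^M)'+(p^M)^2+\lambda^2Q$ satisfies
$$|R|\le C\ell^{-2}(\lambda\ell|Q|^{1/2})^{-M}\le CT^{2-\eta M},$$
with an extra factor $e^{-u}$ on the radial path. The function $p^M+r$ is an
exact solution if and only if
\begin{equation}\label{RIC}
r'+2p^Mr=-R-r^2 .
\end{equation}
Suppose that $\Re\int i\sqrt Q\,du$ does not decrease along the path from
$u'$ to $u$. By \eqref{EST}, the propagator of the left side of \eqref{RIC}
then satisfies
\begin{equation}\label{KER}
\Big|\exp\Big(-2\int_{u'}^up^M\Big)\Big|\le C\,|Q(u)/Q(u')|^{1/2}.
\end{equation}
On an angular path this is $O(T)$, and the path has bounded length. So if
$r_0$ is the initial value of $r$, the integral form of \eqref{RIC} gives
\begin{equation}\label{PROP}
\sup|r|\le CT\big(|r_0|+T^{2-\eta M}\big)
\end{equation}
for as long as $|r|\le T^{-2}$. By continuity, \eqref{PROP} holds along the
whole path whenever its right side is less than $T^{-2}$.

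\medskip\noindent{\it The radial condition.}
Take $\sqrt Q>0$ and integrate inward from infinity. The bound \eqref{KER} is
then $O(1)$, and the contraction principle gives a solution
$r=O(T^{2-\eta M}e^{-u})$ of \eqref{RIC}. Let $\xi(u,z)$ be defined like
$S(z)$ in \eqref{ACT}, with $u$ in place of $u_0$. We obtain the exact
solution
\begin{equation}\label{JOST}
H=Q^{-1/4}\exp\Big(i\lambda\xi-\int_u^\infty
\Big(\sum_{k=1}^M(i\lambda)^{-k}p_k+r\Big)\Big).
\end{equation}
It is asymptotic to $(\cosh u)^{-1/2}e^{i\lambda\cosh u}$ at infinity, and so
does not depend on $M$. By (M3) we may normalize $U=\Re(\gamma H)$, where
$|\gamma|=1$ and $\arg\gamma\in\frac\pi4\Z$.

In the Dirichlet case, let $\Theta$ be the imaginary part of the exponent in
\eqref{JOST} at $u_0$. In the Neumann case, add to it the term
$$\Im\log\frac{H'(u_0)}{i\lambda\sqrt{Q(u_0)}\,H(u_0)}.$$
The boundary condition says that $\Theta+\arg\gamma$ lies in
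$\frac\pi2+\pi\Z$ in the first case and in $\pi\Z$ in the second. Hence
\begin{equation}\label{EXACT}
n_2:=\tfrac4\pi\Theta\ \text{ is an integer, and it determines $\gamma$ up to
sign.}
\end{equation}
Expanding in powers of $\lambda^{-1}$ gives
$\Theta=\lambda S+\sum_{k=1}^M\lambda^{-k}S_k+O(T^{4-\eta M})$. Here $S_k$ is
$\pm\int_{u_0}^\infty p_k\,du$ for odd $k$ and zero for even $k$, plus in the
Neumann case a combination of products of the ratios $(p_j/p_{-1})(u_0)$ with
$\sum(j+1)=k$. Property (i) follows from the bounds above. The $S_k$ are
holomorphic at $z=1$. Near $z=A$, write the integral in the variable $t$ using
\eqref{PK}, and near $t=A$ expand its holomorphic factor in powers of $t-z$.
Termwise integration shows that $S_k$ is meromorphic in $s$, which proves
(ii).

\medskip\noindent{\it The angular condition for $z>1$.}
Choose the branch for which $\sqrt Q\,du=\sqrt{z-\cos^2v}\,dv$. Let $Y(v)$ be
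a solution with $r_0=0$, so that \eqref{PROP} applies. Then
$V=\Re(\gamma Y)$ for some $\gamma\ne0$. At both endpoints $t'=0$. By
\eqref{PK}, the number $Y'(v)/Y(v)$ is therefore, up to an error $O(|r|)$,
purely imaginary and of modulus at least one there. Since $V$ or $V'$ vanishes
at each endpoint, the increment of $\arg Y$ satisfies
\begin{equation}\label{ANG}
\Im\int p^M\,du\in\tfrac\pi2\Z+O(T^{4-\eta M}).
\end{equation}
The left side equals $\lambda I+\sum_{k=1}^M\lambda^{-k}I_k$, where
$I_k=\pm\int p_k\,du$ for odd $k$ and $I_k=0$ for even $k$.

\medskip\noindent{\it The angular condition for $z<1$.}
Choose the branch for which
$$i\sqrt Q\,du=-\frac12\sqrt{\frac{t-z}{t(1-t)}}\;dt,$$
with the root positive on $(z,1)$. This form is positive along the initial
segment. On the semicircle it equals $-\frac i2W\,d\theta$, where
$$\arg W=\tfrac12\big(\theta-\arg(1-t)+\arg(t-z)\big).$$
Here $\theta$ and $-\arg(1-t)$ are two angles of the triangle with vertices
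$0,1,t$. So $0\le\arg W\le\pi$, the real part of the form is non-negative, and
\eqref{KER} holds on the whole path.

Let $\cos^2v_1=t_1$, and on $[0,v_1]$ let $Y$ be the solution with $Y(0)=1$
and $r_0=0$. By \eqref{PROP}, $|Y(v_1)|\ge c\,e^{c\lambda(1-z)}\ge
c\,e^{cT^\eta}$. Normalize $(V,V')(0)$ to be $(1,0)$ or $(0,1)$. Then $V$ is
convex on $[0,v_1]$, so $V(v_1)\ge v_1\ge cT^{-1/2}$. The Wronskian of $V$ and
$Y$ is $O(T)$. Hence $V'/V-Y'/Y=O(T^{-\infty})$ at $v_1$, and \eqref{PROP}
applies to $V$ along the semicircle, with $r_0=O(T^{3-\eta M})$.

The semicircle ends on the line $\Re v=\pi/2$. There $V$ is real or purely
imaginary, by its parity about $\pi/2$. Thus \eqref{ANG} holds with the
integral taken over the semicircle. By \eqref{PK}, each form
$(i\lambda)^{-k}p_k\,du$ is single valued in $z<|t|<1$ and real on $(z,1)$. The
left side of \eqref{ANG} is therefore
$$\frac1{2i}\oint_{|t|=t_1}p^M\,du
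=\lambda I-\frac\pi4+\sum_{k=1}^M\lambda^{-k}I_k ,$$
which defines $I_k$. The first term is found by collapsing the contour onto
$[0,z]$, and the second is the residue of $p_0\,du$.

On both sides of $1$, property (i) for $I_k$ follows from \eqref{EST}. For
even $k$, $I_k$ is zero or a residue, and so is a polynomial in $z$. For odd
$k$, \eqref{PK} shows that $I_k$ is a combination, with polynomial
coefficients, of $z$-derivatives of the complete elliptic integrals
$\int_0^{\min(1,z)}t^j\,dt/\sqrt g$. These have the form required in (ii)
\cite[\S19.12]{DLMF}. The proposition follows with $\Gamma_k=(I_k,S_k)$.
\end{proof}

\subsection{Splitting of the doublets}

\begin{lem}\label{SPLIT}
For large $T$, two distinct regular modes with the same $\lambda$ have
different second labels $n_2$.
\end{lem}

\begin{proof}
Suppose that $(\lambda,z)$ and $(\lambda,\tilde z)$ have the same $n_2$. By
\eqref{EXACT} we may take $U=\Re(\gamma H)$ and $\tilde U=\Re(\gamma\tilde H)$
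with the same $\gamma$. As $u\to\infty$, the functions $H$ and $\tilde H$ have
the same leading behavior, and so do their derivatives. Hence the Wronskian
$U'\tilde U-U\tilde U'$ tends to zero. It also vanishes at $u_0$, by the
boundary condition. Therefore
$$(z-\tilde z)\int_{u_0}^\infty U\tilde U\,du=0 .$$

On the other hand, equality of the labels gives
$\lambda|S(z)-S(\tilde z)|=o(1)$ as $T\to\infty$, and so
$z-\tilde z=o(1/T)$. Moreover
$|\xi(u,z)-\xi(u,\tilde z)|\le|S(z)-S(\tilde z)|$. By \eqref{JOST}, both $H$
and $\tilde H$ equal $Q^{-1/4}e^{i\lambda\xi(u,z)}(1+o(1))$, uniformly for
$u\ge u_0$. Since $Q$ is increasing,
$$\int_{u_0}^\infty Q^{-1/2}e^{2i\lambda\xi}\,du
=\int Q^{-1}e^{2i\lambda\xi}\,d\xi
=O\Big(\frac1{\lambda(A-z)}\Big)=o(1).$$
It follows that $\int U\tilde U\,du=\frac12\int Q^{-1/2}du+o(1)=S'(z)+o(1)$,
which is positive. So $z=\tilde z$, and the modes coincide by (M2).
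\end{proof}

\section{Proof of Theorem \ref{COUNT}}

\subsection{Charts and a zero estimate}

The chart centered at a regular point $(\lambda_0,z_0)$ is given by
$$\lambda=\lambda_0\big(1+\tfrac{\tau}{20}\big),\qquad
z=z_0+\delta(z_0)\tfrac{\zeta}{20},\qquad
\tau,\zeta\in\C,\quad|\tau|,|\zeta|\le2 .$$
Put $F=F_{M(T)}$, where $M(T)\to\infty$. By Proposition \ref{BS}, if $M(T)$
grows slowly enough then the label of every regular mode satisfies
\begin{equation}\label{LABEL}
n=F(\lambda,z)+O(T^{-\infty}),
\end{equation}
and on every chart, for every fixed $M$,
\begin{equation}\label{FE}
F=\tfrac4\pi\lambda(\Gamma+E),\qquad E=O\big(\omega(z_0)T^{-2\eta}\big),\qquad
F-F_M=O_M(T^{-\eta M}).
\end{equation}
In particular $F=O(T)$. We write $\|P\|$ for the largest modulus of a
coefficient of a polynomial $P$, and $\|f\|_\infty$ for the supremum of $|f|$
on the unit polydisc.

\begin{lem}\label{ZERO}
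For each $d$ there is a $B$ with the following property. Let $T\ge B$, let $P$
be a complex polynomial in two variables of degree at most $d$, and in any
chart fix $|\tau|\le1$. Then $f(\zeta)=P(F(\lambda,z))$ satisfies
$$T^{-B}\|P\|\le\|f\|_\infty\le B\max_{j\le B}|f^{(j)}(0)| .$$
\end{lem}

\begin{proof}
Absorbing the factor $\frac4\pi\lambda$ into $P$ does not decrease $\|P\|$. So
we may assume that $f=P(\Gamma+E)$ with $\|P\|=1$. If no $B$ works, there is a
sequence of counterexamples with $B\to\infty$. It suffices to find a
subsequence along which $\|f\|_\infty\ge T^{-C}$ for a fixed $C$, and along
which $f/\|f\|_\infty$ converges uniformly on the unit disc, necessarily to a
non-zero limit.

We may assume that $z_0\to z_*$. If $z_*\notin\{1,A\}$, we let $P$ converge as
well. Then $f$ converges, and its limit is non-zero by Lemma \ref{CURVE}(b).

Now let $z_0$ tend to $z_*\in\{1,A\}$ from one side. By Proposition
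\ref{BS}(ii), $P(\Gamma)$ is a convergent series in the monomials
$s^a\log^js$, with $a\in\Z$ and $j\le d$. The linear map $P\mapsto P(\Gamma)$
is injective on a finite dimensional space. Hence there are $a_0\ge0$ and
$c>0$, depending only on $d$, such that some coefficient with $a\le a_0$ has
modulus at least $c$.

Let $s_0=|z_0-z_*|^{1/2}$, so that $s_0\ge cT^{-1/2}$. By \eqref{FE} we may
truncate $E$ at a fixed order, with an error $O(s_0^{a_0+1})$. This gives
$$f=G+O\big(s_0^{a_0+1}|\log s_0|^d\big),$$
where $G$ is a combination of a fixed finite set of monomials with $a\le a_0$.
The coefficients of $G$ differ from those of $P(\Gamma)$ by $O(1/T)$. Put
$s=s_0\sigma$, where $\sigma=(1\pm\zeta/20)^{1/2}$. Then $G$ lies in the span
of a fixed finite set of linearly independent functions $\sigma^a\log^j\sigma$
of $\zeta$. In this basis, one of its coefficients has modulus at least
$c\,s_0^{a_0}|\log s_0|^{-d}$. So $\|G\|_\infty$ has a lower bound of the same
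size, and it dominates the error. Both assertions follow, the second by
compactness of the unit sphere in the span.
\end{proof}

A coincidence comes from a triple $(\lambda,z,z')$. We use charts centered at
$(\lambda_0,z_0)$ and $(\lambda_0,z_0')$, and put
$$\fcal(\tau,\zeta,\zeta')=\big(F(\lambda,z),F(\lambda,z')\big)\in\C^4 .$$
A cell is the set of real triples with $|\tau|,|\zeta|,|\zeta'|\le T^{-\eta}$.
The triples for which $(\lambda,z)$ and $(\lambda,z')$ are regular are covered
by $O(T^{3\eta}\log^2T)$ cells.

\begin{lem}\label{ZERO3}
For each $d$ there is a $C$ such that the following holds for large $T$. If
$P$ is a polynomial in four variables of degree at most $d$ with $\|P\|=1$,
then $f=P\circ\fcal$ satisfies
$$T^{-C}\le\|f\|_\infty\le C\max_{|\beta|\le C}|\partial^\beta f(0)|.$$
\end{lem}

\begin{proof}
Put $a_{jk}(\tau)=\partial_\zeta^j\partial_{\zeta'}^kf(\tau,0,0)$. Applying
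Lemma \ref{ZERO} in $\zeta$ and in $\zeta'$ gives
$$T^{-2B}\le\|f\|_\infty\le B^2\max_{j,k\le B}\|a_{jk}\|_\infty .$$
If $F$ is replaced by $F_M$ for a suitable fixed $M$, then each $a_{jk}$
changes by $o(T^{-2B})$ and becomes a Laurent polynomial of bounded degree in
$1+\tau/20$. On this finite dimensional space, the supremum norm is controlled
by finitely many derivatives at $\tau=0$.
\end{proof}

\subsection{The determinant method and the proof of part (a)}

We need the following form of the basic lemma of \cite{BP}.

\begin{lem}\label{DET}
Fix integers $k,m\ge1$ and a polydisc $\Delta\subset\C^k$ centered at $0$. Let
$Y\subset\Z^{k+1}$ be a set of points of norm $O(T)$. Suppose that to each
$x\in Y$ are attached $w\in\C^k$ and $y\in\C$, with $|w|=O(T^{-\eta})$ and
$|y|\le1$, in such a way that every monomial satisfies
$$x^\beta=\sum_{i<m}y^i\,g_{\beta i}(w)+O_\beta(T^{-\infty})\qquad(x\in Y),$$
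where the $g_{\beta i}$ are holomorphic and $O_\beta(T^{|\beta|})$ on
$\Delta$. Then for large $T$, the set $Y$ lies on an algebraic hypersurface
whose degree depends only on $k,m,\eta$.
\end{lem}

\begin{proof}
There are $D\asymp d^{k+1}$ monomials of degree at most $d$. Consider the
determinant of their values at $D$ points of $Y$. Expand the $g_{\beta i}$ in
Taylor series and use multilinearity. The only terms that survive involve $D$
distinct functions $y^iw^a$. At most $m(b+1)^k$ of these functions have
$|a|\le b$, so the total degree in $w$ of such a term is at least
$cD^{1+1/k}$, where $c=c(k,m)$ and $d$ is large. The determinant is therefore
$$O_d\big(T^{\,dD-c\eta D^{1+1/k}}\big)+O_d(T^{-\infty}).$$
Since $D^{1/k}/d\to\infty$, this is $o(1)$ for a large fixed $d$. The
determinant is an integer, so it vanishes. Thus the matrix of all the
monomials at all the points of $Y$ has rank less than $D$.
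\end{proof}

Consider the coincidences coming from one cell. By \eqref{LABEL}, Lemma
\ref{DET} applies with $k=3$, $m=1$ and $w=(\tau,\zeta,\zeta')$. So they lie
on a hypersurface of bounded degree. Let $P=0$ be one of its irreducible
components, with $\|P\|=1$, and put
$f=P\circ\fcal/\|P\circ\fcal\|_\infty$. By Lemma \ref{ZERO3} and
\eqref{LABEL}, we have $f=O(T^{-\infty})$ at the triples whose coincidences
lie on $P=0$.

Lemma \ref{ZERO3} and Montel's theorem also show that $f$ belongs to a fixed
compact family of non-zero holomorphic functions on the open unit polydisc.
For each member of the family there are linear coordinates
$(w,y)\in\C^2\times\C$ and a small closed polydisc $|w|\le r_1$, $|y|\le r_2$
in which it has no zeros with $|y|=r_2$. The same choice works for nearby
members, so finitely many choices suffice, with uniform lower bounds on
$|y|=r_2$. The Weierstrass division theorem with bounds \cite[\S7.5]{Ho} now
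gives, on a smaller fixed polydisc,
$$\fcal^\beta=f\,g_\beta(w,y)+\sum_{i<m}y^i\,g_{\beta i}(w),\qquad
g_\beta,\ g_{\beta i}=O_\beta(T^{|\beta|}),$$
where $m$ is bounded independently of $\beta$ and $T$. At our triples the
first term is $O(T^{-\infty})$.

Choose a coordinate of $\C^4$ on which $P$ depends, and apply Lemma \ref{DET}
with $k=2$ to the other three coordinates of the coincidences on $P=0$. We get
a non-zero polynomial $P_1$ of bounded degree which vanishes at these
coincidences. It does not involve the chosen coordinate, so it is not
divisible by $P$. By B\'ezout's theorem, $\{P=P_1=0\}$ has a bounded number of
components, of bounded degree and of dimension at most two. Summing over the
cells proves part (a).

\subsection{Affine invariants of the frequency}

Put $J=\det(F_\lambda,F_z)$ and $K=\det(F_z,F_{zz})$. By \eqref{FE} and
Cauchy's estimates,
$(\lambda\partial_\lambda)^i\partial_z^jE=O(\omega\,\delta^{-j}T^{-2\eta})$.
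Comparing with \eqref{ENDS} and Lemma \ref{CURVE}(a), and using
$|\Gamma'|=O(\log T)$, we find that on the unit polydisc of every chart
\begin{equation}\label{JK}
J=\tfrac{16}{\pi^2}\lambda\big(J_0+o(|J_0(z_0)|)\big),\qquad
K=\tfrac{16}{\pi^2}\lambda^2\big(K_0+o(|K_0(z_0)|)\big),
\end{equation}
uniformly as $T\to\infty$.

We next invert $F$. Let $\acal$ be the affine map which sends
$F(\lambda_0,z_0)$ to $0$ and whose linear part is
$$\Big(\frac{x_2}T,\ \frac{x_1-x_2/\sqrt A}{T\delta|\log\delta|}\Big),\qquad
\Big(\frac{x_1}T,\ \frac{x_2-x_1}{T\delta^{3/2}}\Big),\qquad\text{or}\qquad
\Big(\frac{x_1}T,\ \frac{x_2}T\Big),$$
according as $z_0$ is close to $1$, close to $A$, or neither. Here
$\delta=\delta(z_0)$. As a function of $(\tau,\zeta)$, the map $\acal\circ F$
is uniformly bounded. By \eqref{ENDS} and \eqref{JK}, its Jacobian at $0$ is
bounded away from zero. So $F$ has a holomorphic inverse on
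$\{x\in\C^2:|\acal x|<c\}$, with a uniform $c$. Let $\Lambda(x)$ be the
$\lambda$-component of the inverse. All its derivatives are $O(T)$ on a
slightly smaller set, and $\Lambda(n)=\lambda+O(T^{-\infty})$ for the modes
near the center of the chart.

For any real function $\Lambda$ on a region of $\R^2$, define
$$X=\Lambda_{x_2}\partial_{x_1}-\Lambda_{x_1}\partial_{x_2},\qquad
h=\operatorname{Hess}\Lambda(X,X),$$
and, where $\Lambda h\ne0$,
$$\mathcal D=|\Lambda/h|^{1/2}X,\qquad
\kappa_j=\mathcal D^{j+1}\log|h|\quad(j\ge0).$$
Under an affine change of variables, $X$ is multiplied by the determinant and
$h$ by its square. So the sign of $h$ is invariant, and $\kappa_j$ is
multiplied by $e^{j+1}$, where $e=\pm1$ is the sign of the determinant.

For our function $\Lambda$ we have $X=-J^{-1}\partial_z$. Differentiating
$\Lambda(F(\lambda,z))=\lambda$ twice in $z$ gives
\begin{equation}\label{HD}
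h=K/J^3,\qquad\mathcal D=|\lambda J/K|^{1/2}\,\partial_z .
\end{equation}
We regard the invariants as functions of $(\lambda,z)$. By \eqref{JK},
\eqref{ENDS} and Lemma \ref{CURVE}(a), we have $|h|\ge c/T$, and $h$ has the
sign of $1-z$. The next lemma says that the invariants determine $z$.

\begin{lem}\label{SIG}
Suppose that, along a sequence $T\to\infty$, we have regular points
$(\lambda,z)$ and $(\lambda,z')$ at which $h$ has the same sign, and a sign
$e$ such that for every $j$,
$$\kappa_j(\lambda,z')=e^{j+1}\kappa_j(\lambda,z)+O(T^{-\infty}).$$
Then $z-z'=O(T^{-\infty})$ along a subsequence.
\end{lem}

\begin{proof}
The points $z$ and $z'$ lie on the same side of $1$. We may assume that
$z\to z_*$ and $z'\to z_*'$.

The asymptotics \eqref{ENDS} and \eqref{JK} hold on complex discs of radius
comparable to $\delta$, so they may be differentiated. By \eqref{HD}, along
regular points tending to a singular value we have
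$$\begin{array}{llll}
\partial_\delta\log|h|\sim-1/\delta,&\ \kappa_0^2\sim c\,|\log\delta|/\delta,
&\ \kappa_1/\kappa_0^2\to\frac12&\ (z\to1),\\[3pt]
\partial_\delta\log|h|\sim-2/\delta,&\ \kappa_0^2\sim c/\delta,
&\ \kappa_1/\kappa_0^2\to\frac14&\ (z\to A).
\end{array}$$
The last column uses
$\kappa_1/\kappa_0^2=\partial_\delta\log|\kappa_0|/\partial_\delta\log|h|$.
Away from the singular values $\kappa_0$ is bounded. So if one of $z_*,z_*'$
is singular then both are, and they are equal. The interval between $z$ and
$z'$ then consists of regular points, and on it $|\partial_z\kappa_0^2|\ge1$
for large $T$. This gives the conclusion.

Suppose now that neither limit is singular. Near both limits,
$\kappa_j(\lambda,\cdot)$ converges with all derivatives to
$\partial_\vartheta^j\kappa$, where
$$d\vartheta=|K_0/J_0|^{1/2}dz,\qquad
\kappa=\partial_\vartheta\log|K_0/J_0^3| .$$
These are the centro-affine arc length and curvature of $\Gamma$. In the
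parameter $\vartheta$, the determinants $\det(\Gamma,\Gamma_\vartheta)$ and
$\det(\Gamma_\vartheta,\Gamma_{\vartheta\vartheta})$ have the same modulus.
Expressing $\Gamma_{\vartheta\vartheta}$ in the basis
$\Gamma,\Gamma_\vartheta$ therefore gives
\begin{equation}\label{ODE}
\Gamma_{\vartheta\vartheta}+\tfrac12\kappa\,\Gamma_\vartheta
+(\operatorname{sgn}h)\,\Gamma=0 .
\end{equation}
Let $\vartheta_*$ and $\vartheta_*'$ correspond to $z_*$ and $z_*'$. The
hypothesis and analyticity give
$\kappa(\vartheta_*+\vartheta)=e\,\kappa(\vartheta_*'+e\vartheta)$ for small
$\vartheta$. So $\Gamma(\vartheta_*+\vartheta)$ and
$\Gamma(\vartheta_*'+e\vartheta)$ are two fundamental systems of the same
linear equation, and they differ by an element of $GL_2(\R)$. By Lemma
\ref{CURVE}(c), $z_*=z_*'$ and $e=1$.

The same argument shows that $\kappa$ is not constant near $z_*$, since
otherwise \eqref{ODE} would be invariant under translation. Hence for some $j$
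we have $|\partial_z\kappa_j(\lambda,\cdot)|\ge c$ on a fixed neighborhood of
$z_*$, for large $T$. The hypothesis for this $j$ gives the conclusion.
\end{proof}

\subsection{Proof of part (b)}

Fix a cell, and let $Y\subset\Z^2$ be the set of $n$ such that $(n,\alpha(n))$
is a coincidence coming from it. It suffices to show that $\#Y=O(T)$,
uniformly in the cell and in $\alpha$. Suppose instead that $\#Y/T\to\infty$
along a sequence. The set $Y$ meets $O(T)$ horizontal lines, each in $O(T)$
points. So for any fixed $k_1,k_2$ and large $T$, there are $k_2$ horizontal
lines each containing at least $k_1$ points of $Y$.

Let $\Lambda,\acal$ and $\Lambda',\acal'$ belong to the two charts of the
cell, and put
$$G=\Lambda'\circ\alpha-\Lambda .$$
Then $G=O(T^{-\infty})$ on $Y$. We claim that all derivatives of $G$ are
$O(T^{-\infty})$ on $Y$ as well.

By John's theorem there are affine coordinates $(y_1,y_2)$ in which the convex
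hull of $Y$ contains the disc $|y|\le\frac12$ and lies in $|y|\le1$. After a
rotation, the horizontal lines are the lines $y_2=$ const. In the original
coordinates the hull has diameter $O(T)$ and area at least $\frac12$. So the
linear parts of the coordinate change and of its inverse have norm $O(T)$. The
affine maps $\acal$ and $\acal'\circ\alpha$ are $O(T^{-\eta})$ on $Y$, hence
on its hull. It follows that $G$ is holomorphic and $O(T)$ on the complex
polydisc $|y_1|,|y_2|\le cT^\eta$.

Now let $g$ be a function of one variable, holomorphic and $O(T)$ on a disc of
radius $cT^\eta$. If $|g|\le b$ at $k$ points of the unit disc which are $c/T$
apart, then Lagrange interpolation gives $|g|\le C_k(T^kb+T^{1-\eta k})$ on the
disc of radius $2$. We apply this along each of the $k_2$ lines, and then in
the variable $y_2$. The result is
$$G=O\big(T^{k_2+1-\eta k_1}+T^{1-\eta k_2}\big)\qquad(|y_1|,|y_2|\le2).$$
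Choosing first $k_2$ and then $k_1$ large, and using Cauchy's estimates,
proves the claim.

Take any $n\in Y$, coming from modes $(\lambda,z)$ and $(\lambda,z')$. Each
$\kappa_j$ is an expression in finitely many derivatives of $\Lambda$, with
only powers of $|h|$ and $\Lambda$ in its denominator. These derivatives are
$O(T)$, and $|h|\ge c/T$. By the claim, the invariants of $\Lambda$ and of
$\Lambda'\circ\alpha$ at $n$ differ by $O(T^{-\infty})$, and $h$ has the same
sign for both. By affine invariance and \eqref{LABEL}, the hypotheses of Lemma
\ref{SIG} hold along a subsequence. So $z-z'=O(T^{-\infty})$ along a further
subsequence. Since $S'$ is bounded on $[0,A)$, the two modes then have the same
second label. This contradicts Lemma \ref{SPLIT}, and completes the proof of
Theorem \ref{COUNT}.

\section{Integer points on surfaces and the proof of Theorem \ref{MAIN}}

We use the following theorem of Pila.

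\begin{prop}[\cite{Pi}]\label{PILA}
Let $W\subset\C^r$ be an irreducible variety defined over $\Q$, of dimension
$k\ge1$ and degree $d$. Then $W$ contains $O(T^{k-1+1/d+\eta})$ integer points
of norm at most $T$, with a constant depending only on $r,d,\eta$.
\end{prop}

In each eigenspace which contains at least two regular modes, order the
regular modes cyclically and pair each one with its successor. A pair is
determined by either of its two members, and its labels form a coincidence
$(n,n')$ of norm $O(T)$. Let $W$ be one of the varieties in Theorem
\ref{COUNT}(a). We claim that, among the coincidences on $W$, either $n$ or
$n'$ takes only $O(T^{3/2+\eta})$ values.

If $\dim W\le1$, then $W$ has $O(T)$ integer points of norm $O(T)$. The same
holds if $W$ is a surface not defined over $\Q$, because its integer points
also lie on a distinct conjugate surface. If $W$ is a surface over $\Q$ of
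degree at least two, the claim follows from Proposition \ref{PILA}. Finally,
let $W$ be a rational plane. If it is the graph of an invertible affine map,
the claim follows from Theorem \ref{COUNT}(b). If it is not, one of $n,n'$ is
confined to a line. This proves the claim.

By Lemma \ref{NODAL} each label belongs to $O(\log^2T)$ regular modes. Summing
over the $O(T^{4\eta})$ varieties, we find that there are $O(T^{3/2+6\eta})$
pairs. This counts the regular modes which share their eigenvalue with another
regular mode.

Any other mode with a multiple eigenvalue and $\lambda\in[T,2T]$ is either not
regular, or is the only regular mode in an eigenspace which contains a
non-regular one. By Lemma \ref{NODAL} there are $O(T^{1+\eta}\log T)$ such
modes. Summing over dyadic $T$ gives
$N_{\rm mult}(\lambda)=O(\lambda^{3/2+6\eta})$. Since $\eta$ is arbitrary,
Theorem \ref{MAIN} follows.

\subsection{Hadamard's formula and the proof of Corollary \ref{RIGID}}

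By Klein's oscillation theorem for the elliptic membrane \cite{Ne}, every pair
$(k,l)$ of non-negative integers occurs in Lemma \ref{NODAL}, in each symmetry
class. By Lemma \ref{CURVE}(a), the direction of $(I,S-I)$ is a strictly
monotone function of $z$. So \eqref{KL} shows that the modes with $z$ in any
given open subinterval of $(1,A)$ have positive lower density. By Theorem
\ref{MAIN} and the hypothesis, for each $z_*\in(1,A)$ there is a sequence of
modes with $\lambda\to\infty$ and $z\to z_*$, whose eigenvalues are simple and
satisfy $\dot\lambda=0$.

For a simple Dirichlet eigenvalue with normalized eigenfunction $\Psi$,
Hadamard's formula reads
$2\lambda\dot\lambda=-\int_{\partial\Omega}\dot\rho\,(\partial_\nu\Psi)^2ds$.
Put $b(v)=\dot\rho(v)\,(A-\cos^2v)^{-1/2}$. Since $U'(u_0)\ne0$, the formula
and the symmetry of $\dot\rho$ give $\int_0^{\pi/2}b\,V^2\,dv=0$ along our
sequence. By the proof of Proposition \ref{BS}, $V$ is a multiple of
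$$(z-\cos^2v)^{-1/4}\cos\Big(\lambda\int_0^v\sqrt{z-\cos^2v'}\,dv'
+\theta\Big)+o(1)$$
for some constant $\theta$. The Riemann--Lebesgue lemma then yields
$$\int_0^{\pi/2}\frac{b(v)\,dv}{\sqrt{z_*-\cos^2v}}=0\qquad(1<z_*<A).$$
We conclude by the Abel transform argument of \cite{GM,HZ1}. The integral is
analytic for $z_*>1$, so it vanishes for all such $z_*$. Its expansion at
infinity shows that $b$ is orthogonal to every power of $\cos^2v$. These
powers span a dense subspace of $C[0,\pi/2]$, and hence $\dot\rho=0$.

\begin{thebibliography}{DLMF}

\bibitem[BN]{BN} G. Binyamini and D. Novikov, The Pila--Wilkie theorem for
subanalytic families: a complex analytic approach. Compos. Math. 153 (2017),
2171--2194.

\bibitem[BP]{BP} E. Bombieri and J. Pila, The number of integral points on
arcs and ovals. Duke Math. J. 59 (1989), 337--357.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, Spectre conjoint d'op\'erateurs
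pseudo-diff\'erentiels qui commutent. II. Le cas int\'egrable. Math. Z. 171
(1980), 51--73.

\bibitem[DLMF]{DLMF} {\it NIST Digital Library of Mathematical Functions},
dlmf.nist.gov.

\bibitem[GM]{GM} V. Guillemin and R. B. Melrose, An inverse spectral result
for elliptical regions in $\R^2$. Adv. Math. 32 (1979), 128--148.

\bibitem[Ha]{Ha} P. Habegger, Diophantine approximations on definable sets.
Selecta Math. 24 (2018), 1633--1675.

\bibitem[HZ1]{HZ1} H. Hezari and S. Zelditch, $C^\infty$ spectral rigidity of
the ellipse. Anal. PDE 5 (2012), 1105--1132.

\bibitem[HZ2]{HZ2} H. Hezari and S. Zelditch, Eigenfunction asymptotics and
spectral rigidity of the ellipse. J. Spectr. Theory 12 (2022), 23--52.

\bibitem[HJ]{HJ} L. Hillairet and C. Judge, Generic simplicity of ellipses
(arXiv:2403.07377).

\bibitem[Ho]{Ho} L. H\"ormander, {\it The Analysis of Linear Partial
Differential Operators I}. Springer-Verlag, Berlin, 1983.

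\bibitem[KR]{KR} J. B. Keller and S. I. Rubinow, Asymptotic solution of
eigenvalue problems. Ann. Physics 9 (1960), 24--75.

\bibitem[MS]{MS} J. Meixner and F. W. Sch\"afke, {\it Mathieusche Funktionen
und Sph\"aroidfunktionen}. Springer-Verlag, Berlin, 1954.

\bibitem[Ne]{Ne} A. G. M. Neves, Eigenmodes and eigenfrequencies of vibrating
elliptic membranes: a Klein oscillation theorem and numerical calculations.
Commun. Pure Appl. Anal. 9 (2010), 611--624.

\bibitem[Ol]{Ol} F. W. J. Olver, {\it Asymptotics and Special Functions}.
Academic Press, New York, 1974.

\bibitem[Pi]{Pi} J. Pila, Density of integral and rational points on
varieties. Ast\'erisque 228 (1995), 183--187.

\bibitem[PW]{PW} J. Pila and A. J. Wilkie, The rational points of a definable
set. Duke Math. J. 133 (2006), 591--616.

\bibitem[Si]{Si} C. L. Siegel, \"Uber einige Anwendungen diophantischer
Approximationen. Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), no. 1.

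\bibitem[WWD]{WWD} H. Waalkens, J. Wiersig and H. R. Dullin, Elliptic quantum
billiard. Ann. Physics 260 (1997), 50--90.

\end{thebibliography}

\end{document}
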